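\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\tY}{\widetilde{\mathcal{Y}}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\boxtimes}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}

\theoremstyle{plain}
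\newtheorem*{Main}{Main Theorem}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title{A finiteness theorem for $C_2$-cofinite vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that only finitely many simple, self-dual, $C_2$-cofinite vertex operator algebras of CFT type have a given central charge and a given ribbon category of modules. Rationality is not assumed. A key step is an infinitesimal Torelli theorem: a deformation of such an algebra is trivial if it does not deform the tensor category.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the $C_2$-cofiniteness condition limits the number of vertex algebras, as well as the size of each of them.

Zhu's condition $\dim V/C_2(V)<\infty$ \cite{Zhu96} was given a geometric meaning by Arakawa \cite{Ara12}: for finitely strongly generated $V$ it says that the singular support is zero-dimensional. A vertex operator algebra $V=\bigoplus_{n\ge0}V_n$ is called \emph{strongly finite} if it is simple, self-dual and $C_2$-cofinite, and $V_0=\C\1$. Its grading-restricted generalized modules form a finite braided category $\Rep V$ \cite{Hua09,HLZ}. By work of McRae \cite{McR21,McR26} this is a \emph{modular category}, that is, a finite ribbon category with non-degenerate braiding. It is semisimple only when $V$ is rational.

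Following H\"ohn \cite{Hoh03}, we call the set of isomorphism classes of strongly finite algebras with a given central charge and a given ribbon category a \emph{genus}.

\begin{Main}
Let $\cC$ be a modular category, not necessarily semisimple, and let $c\in\C$. Up to isomorphism there are only finitely many strongly finite vertex operator algebras $V$ of central charge $c$ such that $\Rep V\simeq\cC$ as ribbon categories.
\end{Main}

For unitary rational $V$ this was conjectured in \cite[Conjecture 3.5]{Hoh03}, by analogy with the class number of a lattice. M\"oller and Rayhaun \cite{MR24} reduced the conjecture, for positive algebras in a class of rational genera, to the holomorphic case. For that case Codogni \cite{Cod19} and Carpi and Codogni \cite{CC26} proposed an approach through Teichm\"uller modular forms. The related conjecture that rational vertex algebras have no deformations is verified for affine vertex algebras in \cite{LQ26}.

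Our main concern is the non-rational case. There the algebras can have outer derivations, and Ocneanu rigidity \cite{ENO05} does not apply to their categories. So we do not try to show that deformations vanish. We compare the deformations of $V$ with those of $\Rep V$ instead.

The proof has two parts. In Sections \ref{sec:corr} and \ref{sec:fam} we show that a genus lies in a family of finite type along which the category is constant. In Section \ref{sec:def} we show that a first order deformation with constant category is trivial (Theorem \ref{Th:Torelli}). We first trivialize it after embedding $V$ in an injective module, using pseudo-traces and the transcendence of the Eisenstein series $E_2$. We then descend to $V$, using the non-degeneracy of the braiding.

Wronskian arguments of the kind used in Section \ref{sec:corr} go back to Mathur, Mukhi and Sen \cite{MMS88}. The complex of \S\ref{ss:complex}, and the idea of attaching a cocycle on it to a self-extension of a module, are due to van Ekeren and Heluani \cite{vEH21}.

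\subsection*{Notation}
We work over $\C$. A \emph{module} is an object of $\Rep V$. Its contragredient is $X'$, and $\overline X$ is the product of its weight spaces. A \emph{weight} is a generalized eigenvalue of $L_0$. We write $\Delta_x$ for the weight of $x$ and $\pr_h$ for the projection to weight $h$. We put $T=L_{-1}$ and $L^{(j)}=L^j/j!$.

\section{Correlation functions of strongly finite vertex algebras}\label{sec:corr}

\subsection{Modules and conformal blocks}
We use the following known facts about a strongly finite $V$ with $\Rep V\simeq\cC$.

\smallskip\noindent
(F1) \cite{GN03,Buh02,Miy04} Every weak module is a union of modules. The central charge and all weights are rational. There is $N$ with the following property: for every module $X$ and every $l$, each vector of large weight in $X$ is a sum of vectors $a_{(-j)}x$ with $\Delta_a\le N$ and $j\ge l$.

\smallskip\noindent
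(F2) \cite{Hua05,HLZ,GZ} The coinvariants of modules at moving points of $\PP^1$ form a vector bundle with a regular singular connection. This holds for any non-negatively graded $C_2$-cofinite vertex operator algebra. The conformal blocks with $X_1,\dots,X_n$ at real points $z_1>\dots>z_n$ and $Y'$ at $\infty$ form the space $\Hom(X_1\bx\dots\bx X_n,Y)$. They are computed by products, or by iterates, of the canonical intertwining operators $\Y:X\times Y\to X\bx Y$. Passing a point by its neighbour through the upper or the lower half plane gives the braiding or the reverse braiding. Sewing series converge absolutely and locally uniformly.

\smallskip\noindent
(F3) \cite{Miy04,Fio16,Hua24} Let $\cU$ be the operator of the coordinate change $u\mapsto e^u-1$. Put $\xi=e^u$ and $q=e^{2\pi i\tau}$. For vectors $b,b'$ in modules, the pseudo-traces of products of intertwining operators
\begin{equation}\label{eq:2pt}
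\Y_1(\cU b,1)\,\Y_2(\xi^{L_0}\cU b',\xi)\,q^{L_0-c/24}
\end{equation}
converge for $|q|<|\xi|<1$. Their span continues to a local system on the universal punctured elliptic curve. It is $SL_2(\Z)$-invariant, with $b,b'$ transforming by the automorphy factor raised to the power $L_0$. In particular the pseudo-traces of $q^{L_0-c/24}$ span an $SL_2(\Z)$-invariant space.

\smallskip\noindent
(F4) \cite{GR20,Shi19} The projective objects of $\cC$ are the injective ones, and they form a tensor ideal. The endomorphism algebra of a projective generator is symmetric. The Drinfeld centre is $Z(\cC)\simeq\cC\bx\cC^{\rm rev}$. An object whose double braiding with every object is trivial is a multiple of the unit.

\smallskip
From now on $\cC$ and $c$ are fixed. A \emph{constant} is a number which depends only on them. A \emph{member} is a strongly finite $V$ of central charge $c$ together with a ribbon equivalence $\cC\simeq\Rep V$.

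Let $P$ be the sum of the indecomposable projective objects, and put $M=V\oplus P$. Then $M'\cong M$, and $M\bx M$ is a direct summand of a multiple of $M$. For $f\in\Hom_\cC(M\bx M,M)$ put $\Y_f=f\circ\Y$. We call the numbers
\[
[m_0,m_1,m_2]_f=\bra m_0,\Y_f(m_1,1)m_2\ket\qquad(m_0\in M',\ m_1,m_2\in M)
\]
the \emph{structure constants}. The twist of $\cC$ determines the weights of $M$ modulo $\Z$. It also determines the nilpotent part of $L_0$ as an element of $\End_\cC(M)$, so this nilpotent part can always be absorbed in $f$.

Let $e:M\bx M\to V$ be a non-degenerate pairing, and let $\1'\in V'$ be dual to $\1$. By the formula for adjoint intertwining operators \cite{HLZ},
\begin{equation}\label{eq:pairing}
[\1',m_1,m_2]_e=\bra e^{L_1}e^{\pi iL_0}m_1,e^{L_1}m_2\ket
\end{equation}
for an identification $M\cong M'$. Hence this form is non-degenerate on each $M_{\le t}$.

\subsection{Wronskians}
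A multivalued function has \emph{order $\ge r$} at a point with local coordinate $t$ if it is $O(|t|^{r-\delta})$ in every sector, for every $\delta>0$.

\begin{Lem}\label{Lem:Fuchs}
Consider a monodromy invariant space of dimension $d>0$ of multivalued holomorphic functions on $\PP^1\setminus\{p_1,\dots,p_s\}$. If all its elements have order $\ge r_i$ at $p_i$, then $\sum r_i\le(s-2)(d-1)/2$.
\end{Lem}
\begin{proof}
The Wronskian of a basis is a nonzero $\binom d2$-fold differential with scalar monodromy. By Cauchy's estimates its order at $p_i$ is at least $dr_i-\binom d2$. It is holomorphic elsewhere, and the sum of all its orders is $-2\binom d2$.
\end{proof}

\subsection{Four-point functions}
Take homogeneous $m_0\in M'$ and $m_1,m_2,m_3\in M$, of weights $\Delta_0,\dots,\Delta_3$. Insert them at $\infty,1,z,0$. By (F2) we obtain a function $F(z)$ with values in $\Hom_\cC(M^{\bx3},M)^*$. Its monodromy depends only on $\cC$.

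Every morphism $M^{\bx3}\to M$ is a sum of morphisms $f(1\bx g)$, and also a sum of morphisms $f(g\bx1)$. So $F$ has three expansions, at $0$, $1$ and $\infty$, over the weights $k$ of an intermediate copy of $M$. The terms of weight $k$ are quadratic in the structure constants. Their orders are at least
\begin{equation}\label{eq:orders}
k-\Delta_2-\Delta_3,\qquad k-\Delta_1-\Delta_2,\qquad k+\Delta_2-\Delta_0
\end{equation}
respectively. Here and below, the \emph{coefficients} at $1$ and $\infty$ are taken after the rescaling by $z^{L_0}$ which moves $m_2$ to the point $1$. This rescaling is the same linear operation for all members.

By Lemma \ref{Lem:Fuchs} there is a constant $R\ge\dim\Hom_\cC(M\bx M,M)$ with the following property.
\begin{itemize}
\item[$(*)$] Suppose that a function with the monodromy of $F$ has at least the orders \eqref{eq:orders}, with $k=k_0,k_1,k_\infty$ respectively. If $k_0+k_1+k_\infty>\sum\Delta_i+R$, then it vanishes.
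\end{itemize}
Put $d(t)=\dim M_{\le t}$.

\begin{Lem}\label{Lem:square}
All weights of $M$ are at least $-R$, and $(\dim M_h)^2\le R\,d(4h+3R)$.
\end{Lem}
\begin{proof}
The component of $F$ on $e\bx1$ has the coefficient
\begin{equation}\label{eq:vacuum}
[\1',m_1,m_2]_e\,\bra m_0,m_3\ket
\end{equation}
in weight $k=0$ at $z=1$. If $h$ is the lowest weight of $M$, we can make \eqref{eq:vacuum} nonzero with all $\Delta_i=h$. Then $(*)$ gives $3h\le4h+R$.

Now let $h$ be any weight. Suppose that $\sum m_2\otimes m_3\in M_h\otimes M_h$ satisfies $\sum\pr_k\Y_f(m_2,1)m_3=0$ for all $f$ and all $k\le4h+3R$. By $(*)$ the corresponding $F$ vanishes for all $m_0\in M'_h$ and all homogeneous $m_1\in M_{\le h}$. By \eqref{eq:vacuum} and \eqref{eq:pairing} the tensor is zero. This gives the inequality.
\end{proof}

Let $\cF(\Delta_0,\dots,\Delta_3)$ be the space of all functions with the monodromy of $F$ and with at least the orders \eqref{eq:orders} for $k=-R$. It is finite-dimensional and does not depend on the member. It contains the four-point functions of all members.

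\subsection{Two-point functions on the torus}

\begin{Lem}\label{Lem:rank}
For $b,b'\in M$ the rank of the local system in {\rm(F3)} is bounded by a constant.
\end{Lem}
\begin{proof}
A pseudo-trace of \eqref{eq:2pt} is taken on a module $Y$, and the product of intertwining operators is given by some $h:M\bx M\bx Y\to Y$. The exact functor $Y\mapsto Y_n$ equals $\Hom(E_n,Y)$ for a projective module $E_n$. By Yoneda's lemma, each coefficient of \eqref{eq:2pt} acts on $Y_n$ by $y\mapsto h(1\bx y)g$. Here $g:E_n\to M\bx M\bx E_n$ is independent of $Y$ and $h$. Since $E_n$ is a summand of a multiple of $P$, the pseudo-trace depends linearly on one linear form on $\Hom_\cC(P,M\bx M\bx P)$.
\end{proof}

\begin{Pro}\label{Pro:twothirds}
There is a constant $C$ with the following property. For every $\Delta$, the space $M_\Delta$ is spanned by the vectors
\[
L_{-n}m\quad(n>0),\qquad\quad \pr_\Delta\Y_f(m,1)m'\quad(\Delta_m+\Delta_{m'}\le\tfrac23\Delta+C).
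\]
Likewise $M'_\Delta$ is spanned by the $L_{-n}m$ and by the linear forms $[m,m',\,\cdot\,]_f$ on $M_\Delta$ with $\Delta_m+\Delta_{m'}\le\frac23\Delta+C$.
\end{Pro}
\begin{proof}
Let $b\in M_\Delta$ be nonzero, with $L_nb=0$ for $n>0$. Suppose that $[m,b,m']_f=0$ for all $f$ whenever $\Delta_m+\Delta_{m'}<K$. We show that $K\le\frac23\Delta+C$. This suffices, because permuting the three entries of an intertwining operator changes them only by operators $e^{L_1}$ and $e^{\pi iL_0}$, which do not raise weights.

Every module is a submodule and a quotient of a multiple of $M$. So the vanishing holds for all intertwining operators with $b$ as the middle entry. Put $q_1=\xi$ and $q_2=q/\xi$, and let $b'\in M_\Delta$. Every pseudo-trace of \eqref{eq:2pt} is then a series in the monomials
\begin{equation}\label{eq:monomials}
q_1^{n_1-c/24}q_2^{n_2-c/24},\qquad n_1,n_2\ge-R,\quad n_1+n_2\ge K,
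\end{equation}
with bounded powers of logarithms. By \eqref{eq:pairing} we can choose $b'$ so that the ordinary trace over $V$ has a nonzero coefficient at $(n_1,n_2)=(\Delta,0)$.

Write a lattice as $\Lambda=2\pi i\lambda(\Z+\Z\tau)$. Replace $b,b',u$ by $\lambda^{-L_0}b$, $\lambda^{-L_0}b'$, $u/\lambda$. By (F3) we get a nonzero local system of functions $G(\Lambda,u)$ of bounded rank. The pairs $(\Lambda,u)$ have the coordinates
\[
x=\wp(u),\qquad y_1=\wp'(u),\qquad y_2=\wp''(u).
\]
In these coordinates $g_2=12x^2-2y_2$ and $g_3=-8x^3+2y_2x-y_1^2$, so that
\[
g_2^3-27g_3^2=-432y_1^2x^3+36y_2^2x^2+108y_1^2y_2x-8y_2^3-27y_1^4.
\]
Fix $y_1,y_2$ so that this cubic has three simple roots, $y_2^3/y_1^4$ is not real, and some $G$ is a nonzero function of $x$. As $x$ tends to a root or to $\infty$ we may assume that $q\to0$. For $|q|^{1/2}\le|\xi|\le|q|^{-1/2}$ we have
\begin{equation}\label{eq:y}
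\lambda^3y_1=\frac{\xi(1+\xi)}{(1-\xi)^3}+O(|q|^{1/2}),\qquad
\lambda^4y_2=\frac{\xi(1+4\xi+\xi^2)}{(1-\xi)^4}+O(|q|^{1/2}).
\end{equation}

Near a root $x_0$ we have $|q|\asymp|x-x_0|$ and $|\lambda|\asymp1$. Every limit value of $\xi$ satisfies
\[
y_2^3/y_1^4=(\xi+\xi^{-1}+4)^3/(\xi+\xi^{-1}+2)^2,
\]
and so lies off the unit circle. After a translation of $u$, therefore, $q_1$ and $q_2$ stay in a compact subset of the unit disc. Hence $G$ has order $\ge-R-c/24$ at $x_0$.

Near $\infty$ we have $|q|\asymp|x|^{-3}$ and $|\lambda|\asymp|x|^{-1/2}$. The two rational functions in \eqref{eq:y} are then $O(|x|^{-3/2})$. Their only common zeros are the simple zeros at $0$ and $\infty$. It follows that $|q_1|\asymp|q_2|\asymp|x|^{-3/2}$. By \eqref{eq:monomials}, $G$ has order $\ge\frac32(K-c/12)-\Delta$ at $\infty$.

Lemmas \ref{Lem:Fuchs} and \ref{Lem:rank} now bound $\frac32K-\Delta$ by a constant.
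\end{proof}

\subsection{Characters}

\begin{Pro}\label{Pro:char}
The characters of $V$ and of $P$ take finitely many values on the set of members.
\end{Pro}
\begin{proof}
By (F3) and Lemma \ref{Lem:square}, the character of $M$ at $\tau=iy$ is at most $e^{C_1/y}$ for small $y$, with a constant $C_1$. Hence $\limsup t^{-1/2}\log d(t)$ is at most a constant $C_2$.

The number of weights below $t$ grows linearly. So Lemma \ref{Lem:square} gives $d(t)^2\le C_3t^2d(4t+3R)$ for $t\ge1$, with a constant $C_3$. Put $t_j=4^j(t+R)-R$ and iterate this inequality. We get
\[
\log d(t)\le C_2\sqrt{t+R}+\sum_{j\ge0}2^{-j-1}\log(C_3t_j^2).
\]
Thus each coefficient of the characters is bounded independently of the member.

The difference of two characters, taken from any two members, lies in an $SL_2(\Z)$-invariant space of bounded dimension $r$. The elements of this space have order $\ge-R-c/24$ in $q$. Its Wronskian is a nonzero modular form of weight $r(r-1)$ with a character, and so has order at most $r(r-1)/12$. Hence the order of a nonzero difference is bounded by a constant. A bounded number of coefficients therefore determines the character.
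\end{proof}

\section{Families with a constant category}\label{sec:fam}

\subsection{Structure constants}
Let $\cS$ be a set of members with the same characters of $V$ and $P$. Fix $N$. For each $s\in\cS$ choose bases of $V_h$ and $P_h$ for all $h\le N$. Let $x(s)$ be the list of the coordinates of $\1$ and $\omega$ and of the structure constants in these bases. Let $\cX$ be the Zariski closure of $x(\cS)$ in affine space.

Fix $s_0\in\cS$. A function of $s$ is \emph{regular} if it agrees on $x^{-1}(U)$ with a regular function on $U$, for some open neighbourhood $U\subset\cX$ of $x(s_0)$.

\begin{Pro}\label{Pro:regular}
Let $N$ be larger than a suitable constant. Then the bases extend to all weights so that every structure constant is regular. The extension up to any given weight is defined over a neighbourhood of $x(s_0)$.
\end{Pro}
\begin{proof}
Let $\Delta>N$, and suppose that this has been done for weights $<\Delta$. A vector or covector of weight $<\Delta$ is \emph{admissible} if its coordinates are regular. The operators $L_n$ between weights $<\Delta$ have regular matrices, being given by structure constants with an entry $\omega$.

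In weight $\Delta$, the admissible vectors and covectors are those listed in Proposition \ref{Pro:twothirds}, with $m,m'$ admissible of weight $<\Delta$. We call the two kinds \emph{descendants} and \emph{products}. For large $N$ they span $M_\Delta$ and $M'_\Delta$ at $s_0$.

By $(*)$ we have the following.
\begin{itemize}
\item[$(**)$] If $\sum\Delta_i<3\Delta-R$, then every coefficient of the three expansions of a function in $\cF(\Delta_0,\dots,\Delta_3)$ is a fixed linear combination of the coefficients with $k<\Delta$.
\end{itemize}

First, for $n>0$ the operator $L_n$ takes admissible elements of weight $\Delta$ to admissible elements. For a descendant this follows from the Virasoro relations. For a product it follows from the commutator formula for $L_n$ and $\Y_f$.

Second, the pairing of an admissible covector with an admissible vector of weight $\Delta$ is regular. If one of them is a descendant, use the first step. Otherwise the pairing is a coefficient of a four-point function with $\sum\Delta_i\le\frac43\Delta+2C$, and $(**)$ applies.

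Third, $[m_0,m_1,m_2]_f$ is regular for admissible entries of weight $\le\Delta$. We use induction on the number of entries of weight $\Delta$.

Suppose that one of these entries is a product. Replace it by its two factors. The structure constant becomes a coefficient of a four-point function with $\sum\Delta_i\le\frac83\Delta+C<3\Delta-R$. The coefficients with $k<\Delta$ involve fewer entries of weight $\Delta$, so $(**)$ applies.

Suppose that one of them is a descendant $L_{-n}m$. There is a vector field on $\PP^1$ with leading term $t^{1-n}\partial_t$ at its point, regular elsewhere, and vanishing at the other two points. Its Ward identity expresses the structure constant by operators $L_j$ with $j>-n$ on $m$ and $L_j$ with $j\ge0$ on the other entries. Again fewer entries have weight $\Delta$.

Finally choose admissible vectors and covectors which are bases of $V_\Delta$, $P_\Delta$ and their duals at $s_0$. Their pairing matrix is regular and invertible at $s_0$, and the dimensions do not depend on $s$. So the vectors are bases near $s_0$. The dual bases are regular combinations of admissible covectors.
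\end{proof}

\subsection{First order deformations}
Let $\eps^2=0$. A \emph{deformation} of $V$ is a graded conformal vertex algebra $A$ of central charge $c$, free over $\C[\eps]$, with $A/\eps A=V$. We write $a\mapsto\bar a$ for reduction modulo $\eps$. It is \emph{trivial} if $A\cong V[\eps]$ as graded vertex algebras, by a map which is the identity modulo $\eps$.

We say that $A$ \emph{has constant category} if the following lifts exist.
\begin{enumerate}
\item The module $M$ lifts to a $\C[\eps]$-free graded $A$-module $\widetilde M=A\oplus\widetilde P$ on which $\End_\cC(M)$ acts.
\item The $\Y_f$ lift to intertwining operators $\tY_f$, linear in $f$ and compatible with $\End_\cC(M)$. The unit constraint gives the action of $A$.
\item Products and iterates of the $\tY_f$ converge, and are related by the associativity constraint of $\cC$.
\end{enumerate}
By additivity we then have lifts $\widetilde X$ of all summands $X$ of multiples of $M$. We also have natural and associative intertwining operators $\tY:\widetilde X\times\widetilde Y\to\widetilde{X\bx Y}$.

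\begin{Co}\label{Co:tangent}
Differentiating the structure constants along a tangent vector of $\cX$ at $x(s_0)$ gives a deformation of the member $s_0$ with constant category.
\end{Co}
\begin{proof}
By Proposition \ref{Pro:regular} the structure constants lie in the local ring of $\cX$ at $x(s_0)$. As $x(\cS)$ is dense, they satisfy there every polynomial identity which holds for all members. The axioms for $A$, and conditions (1) and (2), are such identities. The statement that the three expansions belong to one element of the finite-dimensional space $\cF(\Delta_0,\dots,\Delta_3)$ is a system of linear identities among their coefficients. This gives (3). A tangent vector is a homomorphism from the local ring to $\C[\eps]$.
\end{proof}

\section{Deformations of strongly finite vertex algebras}\label{sec:def}

In this section $A$ is a deformation of $V$ with constant category. We regard it as a $C_2$-cofinite vertex algebra over $\C$, with $\eps\in A_0$ and $T\eps=0$.

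A \emph{derivation} from $A$ to a weak $V$-module is a $\C$-linear map $D$ with $DT=TD$ and
\[
D(a_{(n)}b)=\bar a_{(n)}Db+(Da)_{(n)}\bar b .
\]
Here $Y(x,z)\bar b=e^{zT}Y(\bar b,-z)x$ for $x$ in the module. It is enough to check the product rule for $n\ge-1$. Our aim is to find a derivation $A\to V$ with $D\eps=\1$.

\subsection{Chiral chains}\label{ss:complex}
Consider a curve with a coordinate $u$ and a marked point $o$, at which $V$ is inserted. A \emph{section} is an expression $a\otimes f(u)$ with $a\in A$. It acts on $V$ by $a[f]=\Res_of(u)Y(\bar a,u)$. Put $\nabla(a\otimes f)=Ta\otimes f+a\otimes f'$.

A \emph{pair} is an expression $(a,b,f)$, where $f(u,v)=\sum_{n\ge-1}(u-v)^nf_n(v)$ has at most a simple pole on the diagonal. Put
\[
\mu(a,b,f)=\sum_na_{(n)}b\otimes f_n,\qquad (a\otimes g)\cdot(b\otimes h)=\mu(a,b,g(u)h(v)).
\]
The operation $s\cdot{}$ is a derivation of $\mu$, and $\mu$ is skew-symmetric modulo the image of $\nabla$.

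Given spaces of sections and pairs, define a complex $\cK_2\to\cK_1\to\cK_0=V$. The space $\cK_1$ is spanned by the $s\otimes m$, with boundary $sm$. The space $\cK_2$ is spanned by symbols $(s,m)$, with boundary $\nabla s\otimes m$, and by the $(a,b,f)\otimes m$, with boundary
\[
\mu(a,b,f)\otimes m-a\otimes\Res_{v=o}fY(\bar b,v)m+b\otimes\Res_{u=o}fY(\bar a,u)m .
\]
Let sections act on the full dual $V^*$ by $(s\psi)(m)=-\psi(sm)$. A $1$-cocycle is then a linear map $\Phi$ from sections to $V^*$ such that
\begin{equation}\label{eq:cocycle}
\Phi(\nabla s)=0,\qquad \Phi(\mu(a,b,f))=a\Phi_b(f)-b\Phi_a(f).
\end{equation}
Here $a\Phi_b(f)=\sum_ia[g_i]\Phi(b\otimes h_i)$ for the expansion $f=\sum g_i(u)h_i(v)$ at $u=o$, and $b\Phi_a(f)$ is defined symmetrically. The coboundaries are the maps $d\psi:s\mapsto s\psi$.

Sections are $1$-forms with values in the vertex algebra bundle. The map $\nabla$ is its connection and $\mu$ is its chiral product. So all these notions are independent of the coordinate \cite[Chapters 6 and 19]{FB04}.

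\subsection{Deep cocycles on the line}\label{ss:deep}
Take $\PP^1$ with coordinate $z$ and $o=\infty$, and fix an integer $k\ge0$. Let $\Sigma$ be the span of the sections $a\otimes g$ with
\[
g\in(z-1)^{k(\Delta_a+1)}\C[z^{\pm1}].
\]
We use the pairs spanned by the $(a,b,g(z)h(w)/(z-w))$ with $a\otimes g,\,b\otimes h\in\Sigma$.

A section $a\otimes g$ is \emph{$\kappa$-deep} if $g$ vanishes to order $\kappa(\Delta_a+1)$ at $0$. A pair is $\kappa$-deep if both its sections are. Since $a_{(n)}b$ has weight $\Delta_a+\Delta_b-n-1$, the map $\mu$ preserves $\Sigma$ and $\kappa$-deepness.

Let $Z$ be the direct limit, as $\kappa\to\infty$, of the spaces of cocycles on $\kappa$-deep chains. Let $W$ and $H$ be the kernel and the cokernel of $d:V^*\to Z$. A section $y\in\Sigma$ acts on $Z$ by
\[
(y\Phi)(s)=y\Phi(s)-\Phi(y\cdot s)=y\Phi(s)+\Phi(s\cdot y).
\]

\begin{Lem}\label{Lem:module}
This action makes $W$ and $H$ weak $A$-modules at $z=0$.
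\end{Lem}
\begin{proof}
Let $\Phi$ be defined on $\kappa$-deep chains. By \eqref{eq:cocycle}, $y\Phi=d(\Phi(y))$ for $\kappa$-deep $y$. So the action on $H$ extends by continuity to $A\otimes\C((z))$. The commutator formula and the translation and vacuum axioms are clear. It remains to check normally ordered products.

Given a pair $(a,b,f)$, use
\[
\frac1{z-w}=\sum_{0\le i<l}\frac{w^i}{z^{i+1}}+\frac{(w/z)^l}{z-w}
\]
to write $f=f_1+f_2$. Here $f_1=\sum g_i(z)h_i(w)$ is a finite sum and $f_2$ is $\kappa$-deep in $w$. Put
\[
N_{ab}=\sum a[g_i]b[h_i]\Phi+d(a\Phi_b(f_2))\in Z,
\]
and define $N_{ba}$ with the roles of the variables exchanged. We claim that
\begin{equation}\label{eq:normal}
\mu(a,b,f)\Phi=N_{ab}-N_{ba}.
\end{equation}

Let $s$ be a very deep section. Write $s\cdot a$ and $s\cdot b$ for its action on the two entries of a pair. Write $ab(f)$ for the operator on $V^*$ obtained by expanding $f$ at $z=o$. From the definitions,
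\[
N_{ab}(s)=ab(f)\Phi(s)+a\Phi_{s\cdot b}(f)+(s\cdot a)\Phi_b(f_2)+b\Phi_{s\cdot a}(f_1)+\Phi(\mu(s\cdot a,b,f_1)).
\]
The pair $(s\cdot a,b,f_2)$ is $\kappa$-deep, so \eqref{eq:cocycle} turns this into
\[
N_{ab}(s)=ab(f)\Phi(s)+a\Phi_{s\cdot b}(f)+b\Phi_{s\cdot a}(f)+\Phi(\mu(s\cdot a,b,f)).
\]
Subtract the corresponding formula for $N_{ba}(s)$. By the Borcherds identity on $V^*$ and the skew-symmetry of $\mu$, the result is $\mu(a,b,f)\Phi(s)+\Phi(s\cdot\mu(a,b,f))$. This proves \eqref{eq:normal}, which in $H$ is the formula for normally ordered products.

For $W$ the same formula is the Borcherds identity on $V^*$, since the terms with $f_2$ vanish.
\end{proof}

\subsection{Chains on elliptic curves}
Let $S=\C[g_2,g_3]$ and $\cO=S[\wp,\wp']$. Let $\cK$ be the complex over $S$ with $o=0$, with sections in $A\otimes\cO$, and with pairs given by the functions in
\[
\cO\otimes_S\cO\ \oplus\ \cO\cdot\zeta(u,v),\qquad\zeta(u,v)=\zeta(u-v)-\zeta(u)+\zeta(v).
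\]
Its terms are free $S$-modules, graded by total weight and bounded below.

\begin{Lem}\label{Lem:finite}
$\cK$ is homotopy equivalent to a complex of free $S$-modules which has finite rank in degrees $0$ and $1$.
\end{Lem}
\begin{proof}
Put $\cK^0=\cK/(g_2,g_3)\cK$. The minimal graded model of $\cK$ has the terms $H_i(\cK^0)\otimes S$. The space $H_0(\cK^0)$ is a quotient of $V/C_2(V)$. So we must show that $H_1(\cK^0)$ vanishes in large weights.

The functions in $\cK^0$ form the ring $\C[u^{-2},u^{-3}]$. Put $z=1/u$ and $k=0$. Then $\cK^0$ contains the $\kappa$-deep chains for $\kappa\ge2$.

We claim that, for fixed $\kappa$, every chain $a\otimes u^{-j}\otimes m$ of large weight is homologous to a $\kappa$-deep one. Beyond some weight $N$, the space $A$ is spanned by the $Ta$ and by the $a_{(-1)}b$ with $\Delta_a,\Delta_b>0$. Using $\nabla$ and the pairs $(a,b,\zeta(u,v)h(v))$, we may therefore assume that $\Delta_a\le N$. If $j$ is large, the chain is $\kappa$-deep. Otherwise $m$ has large weight. By (F1) we may take $m=\bar b_{(-l)}m'$, with $\Delta_b$ bounded and $l$ large. The boundary of $(a,b,u^{-j}v^{-l})\otimes m'$ then proves the claim.

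Suppose that $H_1(\cK^0)$ is nonzero in infinitely many weights. Choose a cocycle $\Phi=\sum\Phi_n$ whose component of weight $n$ is nonzero on $H_1(\cK^0)$ for all these $n$.

A weak $A$-module is an extension of two weak $V$-modules. So by Lemma \ref{Lem:module} and (F1), a nonzero polynomial in $L_0$ takes $\Phi$ to a coboundary on $\kappa$-deep chains, for some $\kappa$. Now $L_0$ acts on $\Phi_n$ by its weight, up to sign. Hence $\Phi_n$ vanishes on $\kappa$-deep cycles for large $n$. By the claim it vanishes on all cycles, which is a contradiction.
\end{proof}

Now let $k>0$. Define the \emph{symbol} of $\Phi\in Z$ by
\[
\sigma(\Phi)=\Phi(\eps\otimes h),
\]
where $\eps\otimes h\in\Sigma$ is deep and $\int_0^1h\,dz=1$. Since $T\eps=0$, it does not depend on $h$. Since $\eps$ is central and kills $V$, it defines a homomorphism of modules $\sigma:H\to W$.

\begin{Pro}\label{Pro:class}
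For large $k$ there is a class in $H$ which has nonzero symbol and is killed by all sections regular at $0$.
\end{Pro}
\begin{proof}
In this proof we replace $P$ by its summand with integral weights. Put $B=\End(P)$, and let $t$ be a non-degenerate symmetric linear form on $B$. The spaces $P_n$ are projective $B$-modules. For a $B$-linear operator $g$, let $\tr g=\sum_nq^nt_n(g)$, where $t_n(g)$ is $t$ applied to the Hattori--Stallings trace of $\pr_ng$ on $P_n$.

\smallskip\emph{The trace cocycle.}
Embed $S$ in $\C[[q]]$ by means of the lattice $2\pi i(\Z+\Z\tau)$, and put $X(a,\xi)=Y(\xi^{L_0}\cU a,\xi)$. Choose a graded $B$-linear identification $\widetilde P=P[\eps]$. Write the action of $a\in A$ on $P\subset\widetilde P$ as $X(\bar a,\xi)+\eps X^1(a,\xi)$. Define
\[
\Phi^{\tr}(a\otimes f\otimes m)=\CT\big(f\cdot\tr X(m,1)X^1(a,\xi)\big)\in\C((q)).
\]
Here $f$ is expanded in $|q|<|\xi|<1$, and $\CT$ is the constant term in $\xi$.

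To check that this is a cocycle, take a pair $(a,b,f)$. Let $\bra ma^1b\ket$ denote the constant term of $f\cdot\tr X(m,1)X^1(a,\xi)X(\bar b,\eta)$, with $f$ expanded in the order of the operators. We use the same notation for other words. The coefficient of $\eps$ in the Borcherds identity on $\widetilde P$ gives
\[
\Phi^{\tr}(\mu(a,b,f)\otimes m)=\bra ma^1b\ket+\bra mab^1\ket-\bra mb^1a\ket-\bra mba^1\ket .
\]
By the Borcherds identity on $P$, the two other terms of the boundary contribute
\[
-\bra bma^1\ket+\bra mba^1\ket+\bra amb^1\ket-\bra mab^1\ket .
\]
The trace is cyclic and $f$ is elliptic, so $\bra bma^1\ket=\bra ma^1b\ket$ and $\bra amb^1\ket=\bra mb^1a\ket$. Thus the total is zero. Also $\Phi^{\tr}$ kills $\nabla s\otimes m$, because $X(Ta,\xi)=\xi\partial_\xi X(a,\xi)$.

Put $\chi(m)=\tr X(m,1)$. As $X^1(\eps,\xi)=1$, we have
\[
\Phi^{\tr}(\eps\otimes1\otimes m)=\chi(m),\qquad\Phi^{\tr}(\eps\otimes\wp\otimes m)=\tfrac1{12}E_2\,\chi(m).
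\]

\smallskip\emph{Differentiating in $E_2$.}
The series $E_2$ is transcendental over $\C(g_2,g_3)$. So the abstract field $\C((q))$ has a derivation $\partial$ with $\partial S=0$ and $\partial E_2=12$. Then $\partial\circ\Phi^{\tr}$ is an $S$-linear cocycle on $\cK$. Its linear extension $\Phi'$ to $\cK\otimes_S\C[[q]]$ satisfies
\begin{equation}\label{eq:period}
\Phi'\big(\eps\otimes(\wp-\tfrac1{12}E_2)\otimes m\big)=\chi(m).
\end{equation}
The derivation $\partial$ is not continuous. But by Lemma \ref{Lem:finite} we can change $\Phi'$ by a coboundary so that all its values lie in $q^{1-l}\C[[q]]$, for some $l$. This does not affect \eqref{eq:period}, which is a value on a cycle. The coefficient of $q^0$ in $\Phi'$ is then a cocycle on $\cK\otimes_S\C[q]/(q^l)$.

\smallskip\emph{Passing to the line.}
Put $z=\xi/(\xi-1)$. Expansion in $q$ embeds $\cK\otimes_S\C[q]/(q^l)$ in the complex over $\C[q]/(q^l)$ formed with rational functions having poles at $z=0,1,\infty$. For large $k$ and $\kappa$ the image contains the $\kappa$-deep chains. Indeed, a function vanishing to order $l$ at $\xi=0,\infty$ is congruent modulo $q^l$ to the elliptic function $f^\sharp=\sum_{j\in\Z}f(q^j\xi)$. For a pair one sums over both variables.

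We thus obtain $\Phi\in Z$. If $\int_0^1h\,dz=1$, then $(h\,dz/du)^\sharp$ differs from $(dz/du)^\sharp=\frac1{12}E_2-\wp$ by the derivative of an elliptic function. By \eqref{eq:period}, $\sigma(\Phi)=-\chi_0$, where $\chi_0$ is the coefficient of $q^0$ in $\chi$.

\smallskip\emph{Lifting the vacuum.}
For $v\in P$ and $p\in P_0'$ let $v\otimes p$ be the functional $m\mapsto\bra p,X(m,1)v\ket$. For large $k$ the map $v\mapsto v\otimes p$ is a homomorphism $P\to W$. If $(e_i,e_i^*)_{i\le n}$ is a dual basis of the projective $B$-module $P_0$, then $\chi_0=\sum e_i\otimes te_i^*$.

Since $P$ is an injective cogenerator of its blocks, the submodule of $P^n$ generated by $(e_i)$ consists of the tuples which satisfy all $B$-linear relations among the $e_i$. So it contains $(\lambda(e_i)v)$ for all $\lambda\in\Hom_B(P_0,B)$ and $v\in P$. Hence $\sigma(H)$ contains
\[
\textstyle\sum_i\lambda(e_i)v\otimes te_i^*=v\otimes t\lambda .
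\]
Every $p\in P'_0$ is of the form $t\lambda$.

Embed $V$ in $P$ and choose $p$ with $p(\1)\ne0$. The module $\widetilde P$ is projective among weak $A$-modules. Indeed, it suffices to split an extension $E$ of $\widetilde P$ by a weak $V$-module, and this reduces to splitting the extension $E/\eps E$ of $P$. So $v\mapsto\bar v\otimes p$ lifts to a homomorphism $\widetilde P\to H$. The image of the vacuum under $A\to\widetilde P\to H$ is the required class.
\end{proof}

\subsection{Derivations with values in injective modules}

\begin{Pro}\label{Pro:derivation}
There are an injective module $I$, an embedding $\iota:V\to I$ and a weight-preserving derivation $D:A\to I$ with $D\eps=\iota(\1)$.
\end{Pro}
\begin{proof}
Let $\Phi$ represent the class of Proposition \ref{Pro:class}, and put $v=\sigma(\Phi)$. For sections $s$ regular at $0$, choose $\tPhi(s)\in V^*$ linearly so that $s\Phi=d(\tPhi(s))$. We may take $\tPhi=\Phi$ on $\kappa$-deep sections.

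Let $\delta\tPhi$ be the coboundary of this $1$-cochain, that is, the defects in the two identities \eqref{eq:cocycle}. By \eqref{eq:normal} its values lie in $W$.

It is also \emph{local}: for fixed entries in $A$, it depends only on a finite jet of the function at the origin. This is clear for the first identity. For the second, suppose that the numerator of a pair vanishes to high order at $(0,0)$. Then the pair is a $\kappa$-deep pair plus products $s\otimes s'$ with one factor very deep. If $s'$ is very deep, the defect on $s\otimes s'$ is $s'\tPhi(s)-(s\Phi)(s')=0$. The other case follows by skew-symmetry.

Put $e=(z-1)^{3k}$ and $L=\omega\otimes e$. Let $\partial_Ls=\nabla(es)-L\cdot s$ be the Lie derivative along $e\partial_z$. It commutes with $\nabla$, is a derivation of $\mu$, and satisfies $[L,s]=-\partial_Ls$ on $V^*$. Define
\[
\gamma(s)=L\tPhi(s)+\tPhi(\partial_Ls)-s\tPhi(L).
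\]
Then $d(\gamma(s))=0$, and $\gamma$ vanishes on very deep sections. So $\gamma$ is a local cochain with values in $W$. Moreover
\begin{equation}\label{eq:homotopy}
\delta\gamma=L\circ\delta\tPhi+\delta\tPhi\circ\partial_L .
\end{equation}

By locality we may pass to the formal coordinate $t$ at $0$ with $\partial_t=e\partial_z$. In this coordinate $L$ acts on $W$ as $L_{-1}$, and $\partial_L$ differentiates functions along simultaneous translation. Put
\[
Da=\sum_{j\ge0}(-L)^{(j)}\gamma(a\otimes t^j).
\]
Evaluate \eqref{eq:homotopy} on the sections $a\otimes t^j$, or on the pairs $(a,b,(t_1-t_2)^nt_2^j)$ with $n\ge-1$. Apply $(-L)^{(j)}$ and sum over $j$. The right-hand side telescopes to zero.

For sections the result is $DTa=LDa$. For pairs, the term with $\mu$ gives $D(a_{(n)}b)$. The two other terms give $\bar a_{(n)}Db$ and $(Da)_{(n)}\bar b$, because
\begin{align*}
e^{-t_2L}Y(\bar a,t_1)&=Y(\bar a,t_1-t_2)e^{-t_2L},\\
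e^{-t_2L}Y(\bar b,t_2)&=e^{(t_1-t_2)L}Y(\bar b,t_2-t_1)e^{-t_1L}.
\end{align*}
So $D:A\to W$ is a derivation.

To compute $D\eps$, choose $\eps\otimes f_j\in\Sigma$ with $ef_j\equiv t^j$ to high order at $0$. Then
\[
\gamma(\eps\otimes f_j)=L\tPhi(\eps\otimes f_j)+\tPhi(\eps\otimes(ef_j)').
\]
The function $(ef_j)'-jf_{j-1}$ is deep, so $\tPhi$ takes it to a multiple of $v$. For $j=0$ this multiple is $\int_0^1(ef_0)'dz=-1$. Since $Lv=0$, the sum telescopes to $D\eps=-v$.

The weight-preserving component of $D$ is again a derivation, with the same value on $\eps$. As $A$ is finitely generated, (F1) shows that its image lies in a module. Let $I$ be the injective hull of that module. The vector $D\eps\ne0$ is killed by all $a_{(n)}$ with $n\ge0$, so it generates a copy of $V$.
\end{proof}

\subsection{Primitives}
We next construct a substitute for the contour integral of a current with zero mode $D$.

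Put $\cH(X,Y)=Y\bx X^*$, where $X^*$ is the dual object. A vector $\varphi\in\cH(X,Y)$ defines a field $\varphi(w):X\to\overline Y$ by evaluation. Call a linear map $\psi:X\to\overline Y$ \emph{smooth at $w$} if, for each $a$, it commutes with $a[f]$ for all $f\in\C[u^{\pm1}]$ vanishing to high enough order at $w$.

Smooth maps form a weak module, by the argument used for $W$. So by (F1) and (F2), every smooth map is $\varphi(w)$ for a unique $\varphi\in\cH(X,Y)$. The same holds with several modules in place of $X$.

Let $X$ be projective. A \emph{primitive} of $D$ on $X$ is a family of $\C$-linear maps $\psi(w):\widetilde X\to\overline{I\bx X}$ with the following properties.
\begin{enumerate}
\item[(P1)] $\psi(w)\eps x=(\iota\bx1)\bar x$.
\item[(P2)] The component of $\psi(w)$ from weight $h$ to weight $h'$ has entries in $w^{h'-h}\C[\log w]$. Also $\partial_w\psi=T\psi-\psi T$.
\item[(P3)] For each $a\in A$ there is $l$ such that, for $f\in(u-w)^l\C[u^{\pm1}]$,
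\[
a[f]\psi(w)x-\psi(w)a[f]x=-\int_w^{e^{2\pi i}w}f(u)\,\Y(Da,u)\bar x\,du .
\]
\end{enumerate}
Two primitives differ by $\varphi(w)$ with $\varphi\in\cH(X,I\bx X)_0$. Differentiating (P3) shows that $\partial_w\psi$ is smooth. By (P2) it follows that
\begin{equation}\label{eq:psi}
\psi(w)=\psi^0+\int^wJ(u)\,du,\qquad J\in\cH(X,I\bx X)_1 .
\end{equation}
Here $\psi^0$ preserves weights, and the integral is the termwise one without constant term.

\begin{Lem}\label{Lem:primitive}
There are primitives $\psi_X$ on all projective modules $X$, natural in $X$.
\end{Lem}
\begin{proof}
Let $\tY_{\rm ev}:\widetilde{X^*}\times\widetilde X\to A$ correspond to the evaluation. Identify $X\bx I$ with $I\bx X$ by passing $I$ through the upper half plane. Consider the series
\begin{align*}
G(t)&=\bra y,\Y(x_3,w+t)\,D\,\tY_{\rm ev}(x_2,w)x_1\ket,\\
G_a(u,t)&=\bra y,\Y(x_3,w+t)\,Y(Da,u)\,\Y_{\rm ev}(\bar x_2,w)\bar x_1\ket,
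\end{align*}
where $t/w>0$. The second one is an ordinary conformal block.

As $D$ is a derivation, $G$ satisfies the Ward identity for a rational section $a\otimes f$ up to the term
\begin{equation}\label{eq:anomaly}
-\oint f(u)G_a(u,t)\,du .
\end{equation}
The integral is over a circle about $0$ passing between $w$ and $w+t$. The integrand is single-valued on this circle. So \eqref{eq:anomaly} is a period, and it satisfies a regular singular equation in $t$ \cite{Del70}.

Now apply (F2) to $A$. It shows that $G$ satisfies a regular singular system whose right-hand side consists of such periods. Hence $G$ converges, and it has an expansion in terms $t^\alpha\log^jt$ at $t=0$.

For fixed $x_2,x_3$ the exponents $\alpha$ are bounded below independently of $y$ and $x_1$. Indeed, (F1) reduces $y$ and $x_1$ to bounded weights. The sections used for this have $\Delta_a\le N$, can be chosen to kill $x_2$ and $x_3$, and depend holomorphically on $t$ at $t=0$. The singularities of $G_a$ at $t=0$, $u=w$ and $u=w+t$ have order bounded in terms of $a,x_2,x_3$ alone.

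The coefficients of the series $\Y(x_3,t)\bar x_2$ span $X\bx X^*$. Write the image of $\1$ under the coevaluation as a finite sum of such coefficients. Define $\bra y,\psi(w)x_1\ket$ as the same sum of coefficients of the series $G(t)$.

By the zigzag identity, this operation takes $G_a(u,t)$ to $\bra y,\Y(Da,u)\bar x_1\ket$. Since $D(\eps a)=\iota\bar a$, the same identity gives (P1). Property (P2) follows from the homogeneity of $G$ and from $DT=TD$.

To prove (P3), let $f\in\C[u^{\pm1}]$ vanish to order $l$ at $w$. We write $C'$ for numbers independent of $l$, $y$ and $x_1$. The terms of the Ward identity at $w$ and $w+t$ are $O(|t|^{l-C'})$. In \eqref{eq:anomaly} let the circle pass through $w+t/2$. The arc $|u-w|\le|t|^{1/2}$ contributes $O(|t|^{l/2-C'})$.

On the rest of the circle, the expansion of $G_a$ in $t$ converges with ratio $O(|t|^{1/2})$. So up to any given order in $t$ we may replace $G_a$ by finitely many terms of this expansion. For each of these terms, completing the path to a loop based at $w$ changes the integral by $O(|t|^{l/2-C'})$. For large $l$ none of these errors affects the coefficients defining $\psi$. This proves (P3).

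Finally take $X=P$ and $B=\End(P)$. The map $b\mapsto b\psi-\psi b$ is a Hochschild $1$-cocycle with values in $\cH(P,I\bx P)_0$. The functor $(X,Y)\mapsto\cH(X,I\bx Y)_0$ is biexact, so this bimodule is projective. It is also injective, since $B\otimes B^{\rm op}$ is self-injective. Hence we can make $\psi$ commute with $B$. It then extends to all projective modules.
\end{proof}

\subsection{The infinitesimal Torelli theorem}
Let $C^n$ be the space of natural families of vectors
\[
g_{X_1,\dots,X_n}\in\cH(X_1\bx\dots\bx X_n,\ I\bx X_1\bx\dots\bx X_n),
\]
indexed by projective modules, with $C^0=I$. Define
\[
\delta g=1\bx g_{X_2,\dots,X_{n+1}}+\sum_{i=1}^n(-1)^ig_{\dots,X_i\bx X_{i+1},\dots}+(-1)^{n+1}g_{X_1,\dots,X_n}\bx1 .
\]
In the first term the field $g(w)$ passes $X_1$ through the lower half plane, while the factor $I$ of the target passes $X_1$ through the upper half plane. For $g\in I$, the field of $\delta g$ is $\Y(g,e^{2\pi i}w)-\Y(g,w)$.

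\begin{Lem}\label{Lem:DY}
In each weight, the complex $C^\bullet$ is exact in positive degrees.
\end{Lem}
\begin{proof}
Let $E$ be the projective module representing the given weight space. Natural transformations of exact functors are determined on projective objects. So our complex is the Davydov--Yetter complex of the identity functor of $\cC$, with coefficients $E$ and $I$. These carry the two opposite half-braidings.

By \cite{FGS24} its cohomology is the group $\Ext^n(E,I)$ in $Z(\cC)$ relative to $\cC$. As $E$ is projective in $\cC$, its bar resolution is projective in $Z(\cC)$. So this is the absolute Ext group. By (F4) it is
\[
\bigoplus_{i+j=n}\Ext^i_\cC(E,V)\otimes\Ext^j_\cC(V,I),
\]
which vanishes for $n>0$.
\end{proof}

Natural primitives $\psi_X$ define $J\in C^1$ of weight $1$ by \eqref{eq:psi}.

\begin{Lem}\label{Lem:phi}
There is $\varphi\in C^2$ of weight $0$ with $T\varphi=\delta J$ and $\delta\varphi=0$.
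\end{Lem}
\begin{proof}
For $z>0$ consider the three series
\begin{gather*}
\Psi_1=\Y(\psi_{X_1}(w-z)x_1,z)\bar x_2,\qquad\Psi_2=\Y(\bar x_1,z)\psi_{X_2}(w)x_2,\\
\Psi_{12}=\psi_{X_1\bx X_2}(w)\tY(x_1,z)x_2 .
\end{gather*}
In $\Psi_2$ we move the factor $I$ to the left through the upper half plane. By \eqref{eq:psi}, each series is a constant plus the termwise integral in $w$ of a conformal block. So they converge near $w=z$, $0$ and $\infty$ respectively, and they continue to the lower half plane. Put $\Psi=\Psi_1+\Psi_2-\Psi_{12}$. By (P1) it depends only on $\bar x_1$ and $\bar x_2$.

Let $f=(u-w)^lg(u)$, where $g$ has poles only at $0,z,\infty$. Expand $g$ at the relevant point, apply (P3) termwise, and continue in $w$. We find that each of the three series satisfies the Ward identity for $a\otimes f$, up to the integral of
\[
-f(u)\,\Y(Da,u)\Y(\bar x_1,z)\bar x_2\,du
\]
along a loop based at $w$. For $\Psi_1$ the loop goes round $z$. For $\Psi_2$ it goes round $0$, starting on the sheet where the first loop ends. For $\Psi_{12}$ it is the composite of the two. The integrals cancel in $\Psi$, so $\Psi$ is smooth at $w$. Therefore
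\[
\Psi=\varphi_{X_1,X_2}(w)\,\Y(\bar x_1,z)\bar x_2 .
\]
By (P2), $\Psi$ satisfies the translation equations of a conformal block in $z$ and $w$, and it is homogeneous up to logarithms. So $\varphi_{X_1,X_2}$ is independent of $z$ and $w$, and has weight $0$. Differentiating in $w$ gives $T\varphi=\delta J$.

Now take three modules and $z_1>z_2>z_1-z_2>0$. Since the category is constant,
\begin{equation}\label{eq:assoc}
\tY(x_1,z_1)\tY(x_2,z_2)x_3=\tY(\tY(x_1,z_1-z_2)x_2,z_2)x_3 .
\end{equation}
Let $\Psi_{123}$ be $\psi(w)$ applied to \eqref{eq:assoc}. Let $\Psi_i$ be the undeformed block with $\psi$ applied to $x_i$. All four continue to the lower half plane.

Let $z_2<|w|<z_1$. For each weight $n$ of $X_2\bx X_3$, add the two identities which define
\[
\varphi_{X_1,X_2\bx X_3}(w)\Y(\bar x_1,z_1)\pr_n\Y(\bar x_2,z_2)\bar x_3
\]
and
\[
\Y(\bar x_1,z_1)\pr_n\,\varphi_{X_2,X_3}(w)\Y(\bar x_2,z_2)\bar x_3,
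\]
and sum over $n$. The terms with $\psi^0_{X_2\bx X_3}$ cancel for each $n$. The terms with $J_{X_2\bx X_3}$ form the same absolutely convergent double series twice, with opposite signs. The remaining terms are integrals in $w$ of conformal blocks, along paths on which the sewing converges uniformly by (F2). Their constant terms are convergent products of intertwining operators.

Hence the block of $\varphi_{X_1,X_2\bx X_3}+1\bx\varphi_{X_2,X_3}$ is $\Psi_1+\Psi_2+\Psi_3-\Psi_{123}$. Now argue in the same way with the right-hand side of \eqref{eq:assoc}. This shows that $\varphi_{X_1\bx X_2,X_3}+\varphi_{X_1,X_2}\bx1$ has the same block. So $\delta\varphi=0$.
\end{proof}

\begin{Th}\label{Th:Torelli}
A deformation of a strongly finite vertex operator algebra with constant category is trivial.
\end{Th}
\begin{proof}
By Lemmas \ref{Lem:DY} and \ref{Lem:phi}, $\varphi=\delta\varphi'$ with $\varphi'\in C^1$ of weight $0$. Subtracting $\varphi'(w)$ from $\psi(w)$ replaces $J$ by $J-T\varphi'$. So we may assume that $\delta J=0$. By Lemma \ref{Lem:DY} again, $J=\delta j$ with $j\in I_1$.

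The inner derivation $a\mapsto j_{(0)}\bar a$ kills $\eps$. Subtract it from $D$. By the commutator formula and integration by parts,
\[
\psi(w)x-\int_w^{e^{2\pi i}w}\Y(j,u)\bar x\,du
\]
is a primitive of the new derivation. Its derivative is the field of $J-\delta j=0$. So we may assume that $\psi$ is independent of $w$.

Now compare (P3) at two points $w,w'>0$. We get
\[
\int_w^{w'}f(u)\big(\Y(Da,e^{2\pi i}u)-\Y(Da,u)\big)\,du=0
\]
for all polynomials $f$ vanishing to a fixed order at $w$ and $w'$. Hence $\Y(Da,u)$ is single-valued on every projective module.

It follows that the submodule of $I$ generated by $D(A)$ has trivial double braiding with all projective modules, and so with all modules. By (F4) it is a multiple of $V$. Projecting it onto $\iota(V)$ gives a weight-preserving derivation $D:A\to V$ with $D(\eps a)=\bar a$. Its kernel is a graded subalgebra which maps isomorphically onto $V$.
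\end{proof}

\section{Finiteness of the genus}

\subsection{Proof of the Main Theorem}
The \emph{$t$-truncation} of $V$ is the graded space $V_{\le t}$, with its vacuum and with all products $a_{(n)}b$ that land in it. By a \emph{monomial in $V_{\le n}$} we mean a vector $a^1_{(-j_1)}\cdots a^r_{(-j_r)}\1$ with $a^i\in V_{\le n}$ and $j_i\ge1$.

Suppose that the genus is infinite. By Proposition \ref{Pro:char} there is an infinite set $\cS$ of pairwise non-isomorphic members with the same characters of $V$ and $P$. Define $x$ as in Section \ref{sec:fam}. Shrink $\cS$ so that $\cX$ is minimal among the closed sets containing $x(s)$ for infinitely many $s$. Then $\cX$ is irreducible, and every non-empty open subset contains $x(s)$ for almost all $s$.

Pick $s_0\in\cS$. Its algebra is strongly generated by $V_{\le n}$ for some $n$. By Proposition \ref{Pro:regular}, for each $t$,
\begin{equation}\label{eq:span}
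V_{\le t}\text{ is spanned by monomials in }V_{\le n}\text{, for almost all }s\in\cS .
\end{equation}
Discard finitely many members, and use the bases of Proposition \ref{Pro:regular} to increase $N$ until $N\ge2n$. This replaces $\cX$ by a birational variety.

Let $\pi$ be the projection of $\cX$ to the coordinates which describe the $2n$-truncation. The group $\Gamma=\prod_{h\le2n}GL(V_h)$ acts on these coordinates. By Corollary \ref{Co:tangent} and Theorem \ref{Th:Torelli}, the image of $d\pi$ at each point of $x(\cS)$ is tangent to the $\Gamma$-orbit.

Thus at a dense set of points, the rank of the map $\Gamma\times\cX\to\overline{\Gamma\pi(\cX)}$ is the dimension of an orbit. By generic smoothness, one orbit is open in the irreducible variety $\overline{\Gamma\pi(\cX)}$. So we may assume that all members of $\cS$ have the same $2n$-truncation, and that \eqref{eq:span} holds for all of them when $t=2n$.

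This truncation determines the correlation functions
\[
\bra\1',Y(a^1,z_1)\cdots Y(a^r,z_r)\1\ket,\qquad 0<\Delta_{a^i}\le n .
\]
Indeed, such a function vanishes at $z_1=\infty$. Its polar parts in $z_1$ involve the vectors $a^1_{(j)}a^i$ with $j\ge0$, which are known combinations of monomials. So induction on $\sum\Delta_{a^i}$ applies.

In particular, the pairing \eqref{eq:pairing} on the monomials of weight $\le t$ is the same for all members of $\cS$. By \eqref{eq:span} it has rank $\dim V_{\le t}$ for one member, and hence for all. So the monomials span every member. Their linear relations and their products are determined by the correlation functions. All members of $\cS$ are therefore isomorphic as graded vertex algebras.

It remains to compare conformal vectors. Let $\eta$ be the difference of two of them with the same $L_0$, both satisfying the condition $L_1V_1=0$ for self-duality. By skew-symmetry,
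\[
0=\eta_{(1)}\omega=2\eta-TL_1\eta,
\]
so $\eta=Tj$ with $j\in V_1$. Then $-2j_{(1)}V_1=\eta_{(2)}V_1=0$. The invariant form on $V_1$ is non-degenerate, so $j=0$.

Thus all members of $\cS$ are isomorphic, which is a contradiction. \qed

\subsection{Example: triplet algebras}
For $p\ge2$ the triplet algebra $\mathcal W(p)$ is strongly finite and not rational \cite{AM08}. Its central charge is $c_p=1-6(p-1)^2/p$. The genus of $(\Rep\mathcal W(p),\,c_p+8k)$ contains $\mathcal W(p)\otimes V_L$ for every positive definite even unimodular lattice $L$ of rank $8k$. By the Main Theorem this genus is finite for all $p$ and $k$.

\begin{Rem}
Neither the category nor the central charge can be left free. This is shown by the lattice vertex algebras of rank one, and by the tensor powers of $V_{E_8}$. The proof gives no explicit bound for the size of a genus. It also leaves open whether a non-rational strongly finite algebra can have a deformation which changes its category.
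\end{Rem}

\end{document}
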